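\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def \CPb {\overline{\mathbf{CP}}^{\,2}}
\def \R {\mathbf{R}}
\def \Z {\mathbf{Z}}
\def \F {\mathbf{F}}
\def \Sig {\Sigma}
\def \bd {\partial}
\def \x {\times}
\def \DD {\Delta}
\def \fs {\mathfrak{s}}
\def \ft {\mathfrak{t}}
\def \HFK {\widehat{\mathit{HFK}}}
\def \CFK {\mathit{CFK}}
\def \SFH {\mathit{SFH}}
\def \Spinc {\mathrm{Spin}^c}

\begin{document}

\title{Rim Surgery and Knot Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fintushel and Stern proved that, for suitable surfaces, the result of rim
surgery remembers the Alexander polynomial of the knot that was used. They
conjectured that it remembers the knot. We show that for many surfaces whose
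complement has infinite cyclic fundamental group, rim surgery remembers knot
Floer homology. For example:
\smallskip

\noindent{\bf Theorem.} {\em Let $\Sig\subset B^4$ be the Milnor fiber of a
plane curve singularity, and let $\Sig_K$ be obtained by twisted rim surgery
on a homologically essential curve. All of the $\Sig_K$ are topologically
isotopic rel boundary. The diffeomorphism type of $(B^4,\Sig_K)$ determines
the dimension of $\HFK(K,j)$ for every $j$. In particular, every nontrivial
knot produces an exotic surface.}
\smallskip

\noindent For the annulus bounded by the Hopf link, and for a closed torus in
$(S^1\x S^3)\#\CPb$, we recover the whole knot Floer complex, in the latter
case up to mirror image.
\end{abstract}

\maketitle

\section{Introduction}

A smooth surface $\Sig'$ in a $4$-manifold $X$ is an {\it exotic copy} of a
surface $\Sig$ if the pairs $(X,\Sig')$ and $(X,\Sig)$ are homeomorphic but
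not diffeomorphic. The standard way to produce one is the {\it rim surgery}
of Fintushel and Stern \cite{FS}. It starts from a curve $C\subset\Sig$ and a
knot $K\subset S^3$, and returns a surface $\Sig_K\subset X$. For the pairs
that they call SW-pairs, Fintushel and Stern showed that the topological type
of $(X,\Sig_K)$ does not depend on $K$, while its smooth type determines the
Alexander polynomial $\DD_K(t)$. They conjectured that its smooth type
determines $K$.

Their method has since been extended to twisted rim surgery \cite{Kim,KR}, to
surfaces of negative self-intersection \cite{Mark}, and to surfaces in the
$4$-ball \cite{JMZ}, and it has been applied to symmetries of surfaces
\cite{BS}. In each case rim surgery multiplies an invariant by $\DD_K(t)$.
The map induced by a surface on Khovanov homology is not changed at all
\cite{RZ}. We know of no earlier case in which two topologically trivial rim
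surgeries on the same curve have been told apart when the knots have the same
Alexander polynomial.

In this paper we pass from the Alexander polynomial to knot Floer homology.
All Floer groups have coefficients in $\F=\Z/2$, and $\HFK(K,j)$ denotes the
summand of $\HFK(K)$ in Alexander grading $j$. Rim surgery depends on a
push-off of $C$ from $\Sig$. When $\Sig$ is nullhomologous and the push-off
links it once, we call the surgery {\it twisted}; this is the $1$-twist rim
surgery of \cite{Kim,JMZ}.

\begin{thm}\label{milnor}
Let $\Sig\subset B^4$ be the Milnor fiber of a singular point of a reduced
plane curve. Let $C\subset\Sig$ be a homologically essential simple closed
curve, and let $\Sig_K$ be the result of twisted rim surgery on $C$. Each
$\Sig_K$ is topologically isotopic to $\Sig$ rel boundary. If there is a
diffeomorphism of pairs $(B^4,\Sig_{K_1})\to(B^4,\Sig_{K_2})$, then
\[ \dim\HFK(K_1,j)=\dim\HFK(K_2,j)\quad\text{for all } j. \]
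\end{thm}

By \cite{OSg,Gh,Ni}, the smooth type of $\Sig_K$ therefore determines the
genus of $K$ and whether $K$ is fibered. Thus {\it $\Sig_K$ is an exotic copy
of $\Sig$ for every nontrivial knot $K$.} For example, the connected sums of
copies of one nontrivial knot with $\DD_K(t)=1$ give infinitely many
different exotic copies.

The role of SW-pairs is played here by {\it Lefschetz pairs}. These are the
pairs $(X,\Sig)$ in which $X$ is simply connected and $\Sig$ is a regular
fiber of a Lefschetz fibration $X\to D^2$. We require that the fiber be
connected with nonempty boundary, and that the vanishing cycles
$c_1,\dots,c_n$ be homologically essential in it.

\begin{thm}\label{lefschetz}
Let $(X,\Sig)$ be a Lefschetz pair, and let $\Sig_K$ be the result of twisted
rim surgery on a simple closed curve $C$ whose class in $H_1(\Sig;\Z)$ is
different from $0$ and from all of the $\pm[c_i]$. If there is a
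diffeomorphism of pairs $(X,\Sig_{K_1})\to(X,\Sig_{K_2})$, then
$\dim\HFK(K_1,j)=\dim\HFK(K_2,j)$ for all $j$.
\end{thm}

In the simplest examples we can say more. Let $\CFK(K)$ be the full knot
Floer complex, a bigraded complex over $\F[U,V]$ which is defined up to
homotopy equivalence. Write $\overline K$ for the mirror image of $K$.

\begin{thm}\label{closed}
{\rm(a)} Let $X=(S^1\x S^3)\#\CPb$ be the blowup of $S^1\x S^3$ at a point of
the torus $S^1\x(\text{unknot})$. Let $\Sig$ be the proper transform of this
torus, and let $\Sig_K$ be the result of rim surgery on the curve
$S^1\x\{\mathrm{pt}\}$ with its product framing. All of the pairs
$(X,\Sig_K)$ are homeomorphic. If $(X,\Sig_{K_1})$ and $(X,\Sig_{K_2})$ are
diffeomorphic, then $\CFK(K_1)$ is homotopy equivalent to $\CFK(K_2)$ or to
$\CFK(\overline K_2)$.

{\rm(b)} Let $A\subset B^4$ be the annulus $\{xy=\epsilon\}$, and let $A_K$
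be the result of twisted rim surgery on its core. A diffeomorphism
$(B^4,A_{K_1})\to(B^4,A_{K_2})$ has the same consequence as in {\rm(a)}. If
it preserves the orientations of the ball and of the annulus, then
$\CFK(K_1)\simeq\CFK(K_2)$.
\end{thm}

The mirror image cannot be left out of (a), as we shall see in \S5; compare
\cite{Ak}. Part (b) gives the full conclusion of the Fintushel--Stern
conjecture whenever one of the two knots is detected by knot Floer homology.
For instance, if $K_1$ is the unknot, either trefoil, or the figure-eight
knot \cite{OSg,Gh}, then $A_{K_1}$ and $A_{K_2}$ are smoothly isotopic rel
boundary only if $K_2$ is the same knot. We also obtain closed examples in a
simply connected manifold.

\begin{cor}\label{link}
There is a link $\Sig\cup S\subset\CPb$, consisting of a torus and a sphere,
with the following property. The links $\Sig_K\cup S$ obtained by rim surgery
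on a fixed curve in $\Sig$ are all topologically isotopic, and the
diffeomorphism type of $(\CPb,\Sig_K\cup S)$ determines $\CFK(K)$ up to
mirror image.
\end{cor}

The idea of the proofs is simple. The exterior of $\Sig_K$ carries a
circle-valued Morse function. The sutured Floer homology of each regular
level is $\HFK(K)$, and crossing a critical level induces an isomorphism. A
numerical invariant of the exterior can be expected to see only a trace of
these maps, and hence only an Euler characteristic. In the infinite cyclic
cover, however, any other cross-section lies between two levels. The
isomorphism factors through its Floer homology, and so the whole group
survives.

The closest earlier work is that of Levine, Lidman and Piccirillo \cite{LLP}.
They used the Floer homology of nonseparating hypersurfaces to distinguish
closed $4$-manifolds with $b_1>0$, among them manifolds related by knot
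surgeries on knots of Alexander polynomial one. We owe to them the idea of
measuring a $4$-manifold by the Floer homology of its cross-sections. The
passage to cyclic covers in order to see more than an Euler characteristic
goes back to Kronheimer \cite{Kr}. Lemma~\ref{handle} is a sutured form of an
argument of Ozsv\'ath and Szab\'o \cite{OSs}, and the factoring of an
isomorphism through a second knot recalls Zemke's work on ribbon concordance
\cite{Zr}.

The paper is organized as follows. In \S2 we describe $\Sig_K$ and the Morse
function on its exterior, and we deduce topological triviality from a theorem
of Conway and Powell. In \S3 we compute the Floer homology of the levels and
the maps between them. Theorem~\ref{lefschetz} is proved in \S4,
Theorem~\ref{closed} and its corollary in \S5, and Theorem~\ref{milnor} in
\S6.

We should say plainly what is not proved. The conjecture in \cite{FS} was
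made for surfaces with simply connected complement. Our argument needs an
infinite cyclic cover, and it says nothing about that case. Moreover, knot
Floer homology does not determine a knot. We conjecture that the annuli
$A_{K_1}$ and $A_{K_2}$ are smoothly isotopic rel boundary only if $K_1$ and
$K_2$ are isotopic as unoriented knots.

\section{The construction of $\Sig_K$}

\subsection{Rim surgery}
Let $\Sig$ be an oriented surface in an oriented $4$-manifold $X$, and let
$C$ be an oriented simple closed curve in the interior of $\Sig$. A push-off
$\tilde C$ of $C$ from $\Sig$ identifies a neighborhood of $C$ with
$S^1\x(I\x D^2)$, in such a way that $\Sig$ meets it in $S^1\x(I\x\{0\})$.
The surface $\Sig_K$ is obtained by tying $K$ into the arc $I\x\{0\}$.

Let $E$ and $E_K$ be the exteriors of $\Sig$ and $\Sig_K$. Let $m$ be the
meridian of $\Sig$, and let $T=C\x m\subset E$ be the rim torus. By
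\cite[\S2]{FS},
\begin{equation}\label{glue}
E_K=\bigl(E\setminus(T\x D^2)\bigr)\cup\bigl(S^1\x E(K)\bigr),
\qquad s\mapsto\tilde C,\quad \mu\mapsto m,\quad \lambda\mapsto\bd D^2 .
\end{equation}
Here $E(K)$ is the exterior of $K$, with meridian $\mu$ and longitude
$\lambda$, and $s$ is the $S^1$ factor. In particular $\bd E_K=\bd E$.

\subsection{A Morse function on the exterior}
Now let $(X,\Sig)$ be a Lefschetz pair, with fibration $\pi:X\to D^2$, fiber
$F$, and $\Sig=\pi^{-1}(0)$. Place the critical values at distinct points of
the circle $|z|=\frac34$, and trivialize $\pi$ over the disk $|z|\le\frac23$.
The vanishing cycles $c_1,\dots,c_n\subset F$ are taken along radial paths.
We may take
\[ E=\pi^{-1}\{\tfrac14\le|z|\le1\},\qquad T=C\x\{|z|=\tfrac12\}. \]
The map $\theta=\arg\pi:E\to S^1$ measures linking with $\Sig$, so twisted
rim surgery is the case $\tilde C=C+m$ of \eqref{glue}. Throughout we assume
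that $[C]\ne0$ in $H_1(F)$.

The function $\theta$ is Morse, and its restriction to $\bd E$ is a
fibration. Radial parallel transport identifies each regular level with
$F\x[\frac14,1]$. Crossing the $i$th critical level attaches a $2$-handle
along $c_i\x\{\frac34\}$, with framing $-1$ relative to $F$.

Let $Y_K$ be obtained from $F\x[\frac14,1]$ by removing a neighborhood of
$C\x\{\frac12\}$ and gluing in $E(K)$. The meridian of $K$ is glued to a
parallel copy of $C$, and the longitude of $K$ is glued to a meridian of
$C\x\{\frac12\}$. (Depending on orientation conventions, the knot which
appears here is always $K$ or always $\overline K$. The choice affects none
of our statements.)

\begin{lem}\label{morse}
The function $\theta$ extends from $E\setminus(T\x D^2)$ to a Morse function
$\theta:E_K\to S^1$ with no new critical points. Its regular levels are
copies of $Y_K$. Crossing the $i$th critical level attaches a $2$-handle
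along $c_i\x\{\frac34\}$, with framing $-1$ relative to $F$.
\end{lem}

\begin{proof}
Choose $h:E(K)\to S^1$ which is linear near the boundary and has degree one
on $\mu$. By \eqref{glue}, $\theta$ has degrees $1,1,0$ on $s,\mu,\lambda$.
So it extends over $S^1\x E(K)$ as $s+h$. This is a submersion whose levels
are graphs over $E(K)$. The meridian of such a level is $\mu-s$, which is
glued to $m-(C+m)=-C$. Nothing has changed near the critical points or near
the radial segments from them to the circle $|z|=1$.
\end{proof}

Let $A$ be an annular neighborhood of $C$ in $F$. Since $[C]\ne0$, each
component of $F\setminus A$ meets $\bd F$. So $F$ is obtained from $A$ by
attaching $1$-handles. The part of $Y_K$ which lies over $A$ is a copy of
$E(K)$, in which the two components of $\bd A$ are meridians. Hence
\begin{equation}\label{product}
Y_K=E(K)\cup\bigl((\text{$1$-handles of }F)\x[\tfrac14,1]\bigr).
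\end{equation}
It follows that $H_1(Y_K)=H_1(F)$, that $H_2(Y_K)=0$, and that $\pi_1(Y_K)$
is normally generated by the fundamental group of the face $F\x\{1\}$.

\subsection{The complement of $\Sig_K$}
We use the following special case of \cite[Theorem 1.10]{CP}.
\smallskip

\noindent{\bf (CP)} {\em Let $M_0$ and $M_1$ be compact spin $4$-manifolds
with fundamental group $\Z$ and connected boundary. Suppose that
$\pi_1(\bd M_i)\to\pi_1(M_i)$ is onto and that $H_1(\bd M_i;\Z[\Z])$ is a
torsion module. If a homotopy equivalence $M_0\to M_1$ restricts to an
orientation-preserving homeomorphism of the boundaries, then this
homeomorphism extends to a homeomorphism $M_0\to M_1$.}
\smallskip

\noindent(The homotopy equivalence supplies the compatible isometry of
equivariant intersection forms which is required in \cite{CP}.) The
application of this theorem to twisted rim surgery is also due to Conway and
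Powell. We include the argument for the case at hand.

\begin{prop}\label{top}
The map $\theta$ induces an isomorphism $\pi_1(E_K)\to\Z$. If $X$ is spin,
there is a homeomorphism $(X,\Sig_K)\to(X,\Sig)$ which is the identity on
$\bd X$.
\end{prop}

\begin{proof}
The part of $E_K$ over $|z|\le\frac23$ fibers over $S^1$, with fiber a copy
of $Y_K$. Up to homotopy, $E_K$ is obtained from it by attaching $2$-cells
along the curves $c_i$ in the outer face. These curves normally generate
$\pi_1(F)$, because $X$ is simply connected. They therefore normally generate
$\pi_1(Y_K)$, and $\pi_1(E_K)=\Z$.

There is a map $E(K)\to S^1\x D^2$ which is a homeomorphism on the boundary
and an isomorphism on integral homology. Take its product with $S^1$, and
extend by the identity. This gives a map $E_K\to E$ which is the identity on
the boundary. In the infinite cyclic covers, the piece $S^1\x E(K)$ becomes
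$\R\x E(K)$. By the Mayer--Vietoris sequence, the lifted map is an
isomorphism on homology. The covers are simply connected, so $E_K\to E$ is a
homotopy equivalence.

Since $\theta$ fibers $\bd E$ with compact connected fiber, the hypotheses on
the boundary in (CP) hold. Thus there is a homeomorphism $E_K\to E$ which is
the identity on the boundary. Extend it over the tubular neighborhoods of the
surfaces.
\end{proof}

\section{The sutured manifold $Y_K$}

We regard $Y_K$ as a balanced sutured manifold. Its sutures are the annuli
$\bd F\x[\frac14,1]$, and its two faces are $F\x\{\frac14\}$ and $F\x\{1\}$.
We need the following properties of Juh\'asz's sutured Floer homology.

\begin{enumerate}
\item[(S1)] The group $\SFH(Y)$ is finite-dimensional. It is the direct sum
of groups $\SFH(Y,\fs)$, indexed by an affine space $\Spinc(Y)$ over $H_1(Y)$
\cite{J1}. Reversing the orientation of $Y$, or of the sutures, changes the
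dimensions of the summands only by an affine relabelling with linear part
$\pm1$ \cite{FJR}.

\item[(S2)] If $\bd Y$ is connected and one of the faces is compressible,
then $\SFH(Y)=0$. This follows from \cite[Propositions 9.15 and 9.18]{J1}.

\item[(S3)] A {\it special cobordism} $W$ from $Y^-$ to $Y^+$ is an oriented
cobordism whose lateral boundary $Z$ is a product compatible with the
sutures. Its relative $\Spinc$ structures form an affine space over
$H^2(W,Z)\cong H_2(W,Y^-\cup Y^+)$. For each of them there is a map
\[ F_{W,\ft}:\SFH(Y^-,\ft|_{Y^-})\to\SFH(Y^+,\ft|_{Y^+}), \]
which is a diffeomorphism invariant. We write $F_W$ for the sum of these
maps. Suppose that $W=W_1\cup_YW_2$ with $H_2(Y)=0$. Then $\Spinc$ structures
on $W$ correspond bijectively to pairs which agree on $Y$, and
\[ F_{W,\ft}=F_{W_2,\ft|_{W_2}}\circ F_{W_1,\ft|_{W_1}}. \]
See \cite[\S8]{J2}.

\item[(S4)] For a framed knot $c$ in the interior of $Y$ there is an exact
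triangle
\[ \SFH(Y)\to\SFH(Y_{-1}(c))\to\SFH(Y_0(c))\to\SFH(Y), \]
in which the first map is induced by the $2$-handle cobordism
\cite[\S4]{GW}.
\end{enumerate}

\begin{lem}\label{level}
There is an $\fs_0\in\Spinc(Y_K)$ such that
\[ \dim\SFH(Y_K,\fs_0+j[C])=\dim\HFK(K,j)\quad\text{for all }j\in\Z. \]
All other summands of $\SFH(Y_K)$ vanish.
\end{lem}

\begin{proof}
The sutured Floer homology of $E(K)$ with two meridional sutures is
$\HFK(K)$, and its $\Spinc$ decomposition is the Alexander grading
\cite[Proposition 9.2]{J1}. By \eqref{product}, a Heegaard diagram for $Y_K$
is obtained from one for $E(K)$ by attaching bands to the boundary of the
Heegaard surface. This does not change the chain complex. The difference of
the $\Spinc$ structures of two generators is replaced by its image under the
injection $H_1(E(K))\to H_1(Y_K)$, which sends $\mu$ to $\pm[C]$. The sign is
immaterial, since $\dim\HFK(K,j)=\dim\HFK(K,-j)$.
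\end{proof}

Let $\tilde E_K$ be the infinite cyclic cover of $E_K$, and let
$\tilde\theta:\tilde E_K\to\R$ be a lift of $\theta$. For regular values
$u<v$, put
\[ Y_u=\tilde\theta^{-1}(u),\qquad W_{u,v}=\tilde\theta^{-1}[u,v]. \]
Then $W_{u,v}$ is a special cobordism between two copies of $Y_K$.

\begin{lem}\label{handle}
The map $F_{W_{u,v}}$ is an isomorphism.
\end{lem}

\begin{proof}
It is enough to cross one critical level. By Lemma~\ref{morse}, the map is
then the first map of (S4) for $c=c_i\x\{\frac34\}$, framed by $F$. The
annulus $c_i\x[\frac34,1]$ is disjoint from the copy of $E(K)$. After
$0$-surgery on $c$, it closes up to a disk whose boundary is the essential
curve $c_i$ in the face $F\x\{1\}$. By (S2), the third group in the triangle
is zero.
\end{proof}

We next keep track of the Alexander grading. For small $\epsilon>0$, let
$B\cong C\x\R$ be the preimage in $\tilde E_K$ of the torus
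$C\x\{|z|=\frac14+\epsilon\}$. This cylinder meets each regular level in a
copy of $C$. Let $\beta$ be its Poincar\'e dual. Adding $\beta$ to a $\Spinc$
structure on $W_{u,v}$ adds $[C]$ to its restrictions to both ends.

\begin{prop}\label{graded}
Suppose that $[C]\ne\pm[c_i]$ for all $i$. There is a
$\ft\in\Spinc(W_{u,v})$ such that every map $F_{W_{u,v},\ft+j\beta}$,
$j\in\Z$, is an isomorphism between the corresponding summands, and the
domains of these maps add up to $\SFH(Y_u)$.
\end{prop}

\begin{proof}
First suppose that $W=W_{u,v}$ contains a single critical point, with
vanishing cycle $c$. Since $[c]$ has infinite order and $H_2(Y_u)=0$, we have
$H_2(W)=0$. So there is an exact sequence
\[ 0\to H_2(W,Y_u\cup Y_v)\to H_1(Y_u)\oplus H_1(Y_v)\to
H_1(W)=H_1(F)/[c]. \]
In particular, a $\Spinc$ structure on $W$ is determined by its restrictions
to the two ends.

Let $\ft$ and $\ft'$ be $\Spinc$ structures which induce nonzero maps. By
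Lemma~\ref{level}, their restrictions to $Y_u$ differ by some $j[C]$, and
their restrictions to $Y_v$ differ by some $j'[C]$. By exactness,
$(j-j')[C]$ is a multiple of $[c]$. The classes $[C]$ and $[c]$ are primitive
and differ even up to sign, so they are linearly independent. Hence $j=j'$,
and $\ft'=\ft+j\beta$. Different values of $j$ give different restrictions at
both ends. Thus $F_W$ is the direct sum of the maps $F_{W,\ft+j\beta}$, and
the claim follows from Lemma~\ref{handle}.

In general, cut $W_{u,v}$ into pieces of this kind. By Lemma~\ref{level}, we
can add multiples of $\beta$ to the $\Spinc$ structures on the successive
pieces so that they agree on the intermediate levels. Now apply (S3).
\end{proof}

\section{Lefschetz pairs and knot Floer homology}

We can now compare two rim surgeries.
\smallskip

\noindent{\bf Theorem \ref{lefschetz}.} {\em Let $(X,\Sig)$ be a Lefschetz
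pair, and let $\Sig_K$ be the result of twisted rim surgery on a simple
closed curve $C$ whose class in $H_1(\Sig;\Z)$ is different from $0$ and from
all of the $\pm[c_i]$. If there is a diffeomorphism of pairs
$(X,\Sig_{K_1})\to(X,\Sig_{K_2})$, then $\dim\HFK(K_1,j)=\dim\HFK(K_2,j)$ for
all $j$.}

\begin{proof}
By the uniqueness of tubular neighborhoods, there is a diffeomorphism
$\varphi:E_{K_1}\to E_{K_2}$ which preserves the decomposition of $\bd E$
into $F\x S^1$ and the exterior of $\bd\Sig$ in $\bd X$. By
Proposition~\ref{top}, $\varphi^*[\theta]=\pm[\theta]$. Both parts of $\bd E$
are fibered by $\theta$, and a fibration of such a $3$-manifold over the
circle is determined up to isotopy by its cohomology class \cite{Wa}. After
an isotopy of $\varphi$, we may therefore assume that
$\theta\circ\varphi=\pm\theta$ near $\bd E$, and that $\varphi$ preserves the
sutures and each of the two faces.

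Take a regular level in $E_{K_2}$, pull it back by $\varphi$, and lift it to
a hypersurface $Y'\subset\tilde E_{K_1}$. As a sutured manifold, $Y'$ is
$Y_{K_2}$ up to orientations. It separates the two ends of $\tilde E_{K_1}$,
and near the boundary it agrees with a level of $\tilde\theta$. Since $Y'$ is
compact, it lies strictly between two regular levels $Y_u$ and $Y_v$. It then
cuts $W_{u,v}$ into two special cobordisms,
\[ W_{u,v}=W_1\cup_{Y'}W_2 . \]
If $\epsilon$ is small, the cylinder $B$ meets $Y'$ in a curve parallel to
the copy of $C$ in the inner face. Under $\varphi$ this becomes a simple
closed curve $C'\subset F$ with $[C']\ne0$.

Let $\ft$ be as in Proposition~\ref{graded}, and let $\fs$ and $\fs'$ be its
restrictions to $Y_u$ and $Y'$. Since $H_2(Y')=0$, property (S3) shows that
the isomorphism $F_{W_{u,v},\ft+j\beta}$ factors through
$\SFH(Y',\fs'+j[C'])$. So for every $j$ we have an injection
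\begin{equation}\label{inject}
\SFH(Y_u,\fs+j[C])\hookrightarrow\SFH(Y',\fs'+j[C']).
\end{equation}
The targets are distinct summands of $\SFH(Y')$. Summing over $j$, and using
Lemma~\ref{level} and (S1), we get $\dim\HFK(K_1)\le\dim\HFK(K_2)$. The same
argument applies to $\varphi^{-1}$, so equality holds. Hence every map
\eqref{inject} is an isomorphism, and the targets add up to $\SFH(Y')$.

If $\HFK(K_1)$ is supported in a single Alexander grading, the same is now
true of $\HFK(K_2)$. This grading is $0$ by symmetry, and we are done.
Otherwise $\SFH(Y')$ has two nonzero summands whose indices differ by a
nonzero multiple of $[C']$. By Lemma~\ref{level} for $K_2$, this difference
is also a multiple of $[C]$. Both classes are primitive, so $[C']=\pm[C]$.
Thus there is an integer $a$ such that
\[ \dim\HFK(K_1,j)=\dim\HFK(K_2,\pm j+a)\quad\text{for all }j. \]
Both Alexander gradings are symmetric about $0$. So $a=0$, and the sign can
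be dropped.
\end{proof}

\section{Rim surgery on a closed torus}

In this section $X=(S^1\x S^3)\#\CPb$, and $\Sig$ is the torus of
Theorem~\ref{closed}(a). The surface $\Sig_K$ is the proper transform of
$S^1\x K$ under the blowup at one of its points. Its exterior $\Phi_K$ is
obtained from $S^1\x E(K)$ by attaching a $2$-handle along
$\{\mathrm{pt}\}\x\mu$ with framing $-1$. In particular, the meridian of
$\Sig_K$ is nullhomotopic in the complement, as it is in \cite{FS}, and
$\pi_1(\Phi_K)=\Z$. For the unknot, $\Phi_K$ is the fishtail neighborhood.
Let $\theta:X\to S^1$ be the blowdown followed by the projection.

The annulus $A=\{xy=\epsilon\}$ is a fiber of a Lefschetz fibration on $B^4$
with one vanishing cycle, the core $C$ of $A$. The two parts of
Theorem~\ref{closed} are linked by the following observation.

\begin{lem}\label{fishtail}
The exterior of $A_K$ in $B^4$ is diffeomorphic to $\Phi_K$, by a
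diffeomorphism which preserves the orientation and the class $[\theta]$.
\end{lem}

\begin{proof}
When $F$ is an annulus, the part of $E$ over $|z|\le\frac23$ is a tubular
neighborhood of the rim torus. So the corresponding part of $E_K$ is
$S^1\x E(K)$. Use the product structure whose slices are the levels of
$\theta$. By the proof of Lemma~\ref{morse}, the curve $C$ is a meridian of
such a slice. The rest of $E_K$ is the Lefschetz $2$-handle, attached along
$C$ with framing $-1$. (The convention on mirror images made in \S2 applies
here as well.)
\end{proof}

We now use Zemke's link cobordism maps \cite{Z1,Z2}. Let $(W,P)$ be a
cobordism from $(S^3,K)$ to $(S^3,K')$, where $P$ is an annulus decorated by
two arcs which run from one end to the other. Each $\fs\in\Spinc(W)$ induces
an $\F[U,V]$-linear chain map $G_{W,\fs}:\CFK(K)\to\CFK(K')$. Up to homotopy,
these maps are diffeomorphism invariants and are compatible with composition.
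The map $G_{W,\fs}$ is homogeneous of bidegree
\[ \left(\frac{c_1(\fs)^2-2\chi(W)-3\sigma(W)}{4},\
\frac{(c_1(\fs)-2\,\mathrm{PD}[P])^2-2\chi(W)-3\sigma(W)}{4}\right). \]
Setting $U=V=0$ and taking homology gives a map $\hat G_{W,\fs}$ on $\HFK$.
Recall that a homogeneous chain map between finitely generated free bigraded
complexes over $\F[U,V]$ is a homotopy equivalence as soon as it is a
quasi-isomorphism modulo $(U,V)$.

Cutting $(X,\Sig_K)$ along a level of $\theta$ gives a cobordism $(W_0,P_0)$
from $(S^3,K)$ to itself. Here $W_0$ is obtained from $I\x S^3$ by attaching
a $2$-handle along a meridian of $K$ with framing $-1$, and $P_0=I\x K$.

\begin{lem}\label{blowup}
There is an $\fs_0\in\Spinc(W_0)$ for which $G_{W_0,\fs_0}$ is a homotopy
equivalence.
\end{lem}

\begin{proof}
The $2$-handle is attached in the complement of $K$. So
$\sum_\fs\hat G_{W_0,\fs}$ is given by the count of triangles which defines
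the corresponding map on the sutured Floer homology of $E(K)$. This is an
isomorphism, by Lemma~\ref{handle} with $F$ an annulus.

The class $e=\mathrm{PD}[P_0]$ generates $H^2(W_0)$ and has square $-1$. Let
$\fs_k$ be the $\Spinc$ structure with $c_1(\fs_k)=(2k+1)e$. Since
$\chi(W_0)=1$ and $\sigma(W_0)=-1$, the map $G_{W_0,\fs_k}$ has bidegree
$(-k^2-k,\,-k^2+k)$. It therefore lowers the sum of the two gradings by
$2k^2$. Thus $\hat G_{W_0,\fs_0}$ is the associated graded map of a filtered
automorphism of the finite-dimensional space $\HFK(K)$, and so it is an
isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
As in Proposition~\ref{top}, collapsing $E(K)$ to a solid torus gives a
homotopy equivalence from $\Phi_K$ to the exterior of $\Sig$ which is the
identity on the boundary. By Lemma~\ref{fishtail}, these manifolds are spin
and satisfy the other hypotheses of (CP). So there is a homeomorphism
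$(X,\Sig_K)\to(X,\Sig)$ which restricts to the standard identification of the
tubular neighborhoods.

Let $\varphi:(X,\Sig_{K_1})\to(X,\Sig_{K_2})$ be a diffeomorphism. It
preserves the orientation of $X$, since the intersection form is negative
definite. Reflecting both factors of $S^1\x S^3$ and blowing up gives a
diffeomorphism $(X,\Sig_K)\to(X,\Sig_{\overline K})$ which reverses
$[\theta]$. (This is why the mirror image is unavoidable.) For (a) it
therefore suffices to prove the following statement:
\begin{equation}\label{claim}
\text{if }\varphi^*[\theta]=[\theta],\text{ then }\CFK(K_1)\simeq\CFK(K_2).
\end{equation}
Reversing the orientation of a knot does not change its complex, so we need
not keep track of the orientations of the tori.

Pass to the infinite cyclic cover of $X$, in which $\Sig_{K_1}$ becomes a
cylinder. Pull back a level of $\theta$ by $\varphi$ and lift it. We obtain a
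$3$-sphere $S'$ which separates the two ends and meets the cylinder
transversely in one circle. As a knot in $S'$, this circle is $K_2$. Choose
two levels on opposite sides of $S'$. The region $(W,P)$ between them is a
composite of copies of the cobordism $(W_0,P_0)$ for $K_1$. By
Lemma~\ref{blowup}, there is an $\fs\in\Spinc(W)$ for which $G_{W,\fs}$ is a
homotopy equivalence.

The circle $P\cap S'$ is essential in the annulus $P$. We may isotope the two
decorating arcs so that each meets it once. Then $S'$ cuts $(W,P)$ into
decorated cobordisms $W_1$, from $K_1$ to $K_2$, and $W_2$, from $K_2$ to
$K_1$. We have
\[ G_{W,\fs}\simeq G_{W_2,\fs|_{W_2}}\circ G_{W_1,\fs|_{W_1}}. \]
Hence $\hat G_{W_1,\fs|_{W_1}}:\HFK(K_1)\to\HFK(K_2)$ is injective. The same
argument for $\varphi^{-1}$ shows that the two groups have equal dimension,
so this map is an isomorphism. Therefore $G_{W_1,\fs|_{W_1}}$ is a
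homogeneous homotopy equivalence. Its bidegree is $(0,0)$, because setting
either variable equal to $1$ turns both complexes into the Heegaard Floer
complex of $S^3$ with its absolute grading. This proves \eqref{claim}, and
with it (a).

For (b), Lemma~\ref{fishtail} turns a diffeomorphism
$(B^4,A_{K_1})\to(B^4,A_{K_2})$ into a diffeomorphism
$\Phi_{K_1}\to\Phi_{K_2}$. The boundary of $\Phi_K$ is a circle bundle of
Euler number $\pm1$ over the torus, and this fibration is unique up to
isotopy \cite{Wa2}. So after an isotopy the diffeomorphism extends over the
disk bundles, giving a diffeomorphism $(X,\Sig_{K_1})\to(X,\Sig_{K_2})$. Now
(a) applies. If the original diffeomorphism preserves the orientations of the
ball and of the annulus, then it preserves linking numbers. It therefore
preserves $[\theta]$, and \eqref{claim} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{link}]
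Choose a circle $S^1\x\{q\}$ in the tubular neighborhood of $\Sig$, disjoint
from $\Sig$, from the exceptional sphere, and from the region in which $K$ is
tied. Surgery on this circle with the product framing turns $X$ into $\CPb$.
Let $S$ be the belt sphere of the surgery.

The homeomorphisms $(X,\Sig_K)\to(X,\Sig)$ found above are the identity near
the circle. So they give homeomorphisms
$(\CPb,\Sig_K\cup S)\to(\CPb,\Sig\cup S)$. These preserve the generator
$[\Sig]$ of $H_2(\CPb)$, and hence are topologically isotopic to the identity
\cite{Q}.

Conversely, a diffeomorphism between two of the links must preserve the
component $S$. Every diffeomorphism of $S^1\x S^2$ extends over $S^1\x B^3$.
So we may undo the surgery and obtain a diffeomorphism
$(X,\Sig_{K_1})\to(X,\Sig_{K_2})$. Now apply Theorem~\ref{closed}(a).
\end{proof}

\section{Rim surgery on Milnor fibers}

It remains to prove the first theorem of the introduction.
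\smallskip

\noindent{\bf Theorem \ref{milnor}.} {\em Let $\Sig\subset B^4$ be the Milnor
fiber of a singular point of a reduced plane curve. Let $C\subset\Sig$ be a
homologically essential simple closed curve, and let $\Sig_K$ be the result
of twisted rim surgery on $C$. Each $\Sig_K$ is topologically isotopic to
$\Sig$ rel boundary. If there is a diffeomorphism of pairs
$(B^4,\Sig_{K_1})\to(B^4,\Sig_{K_2})$, then $\dim\HFK(K_1,j)=\dim\HFK(K_2,j)$
for all $j$.}

\begin{proof}
A Morsification of the singularity is a Lefschetz fibration $B^4\to D^2$ with
fiber $\Sig$. Its vanishing cycles $c_1,\dots,c_n$ form a basis of
$H_1(\Sig)$, and their Dynkin diagram is connected \cite{AGV}. So
$(B^4,\Sig)$ is a Lefschetz pair. Proposition~\ref{top} gives a homeomorphism
$(B^4,\Sig_K)\to(B^4,\Sig)$ which is the identity on $S^3$. By the Alexander
trick, it is isotopic to the identity rel boundary.

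If $n=1$, the singularity is a node and $C$ is the core of the annulus $A$.
Since $\dim\HFK(K,j)=\dim\HFK(\overline K,j)$, the second statement follows
from Theorem~\ref{closed}(b).

Suppose that $n\ge2$. If $[C]\ne\pm[c_i]$ for all $i$, apply
Theorem~\ref{lefschetz}. Otherwise, since the Dynkin diagram is connected,
some vanishing cycle $c_l$ has nonzero algebraic intersection with $C$. Drag
the point $0\in D^2$ around the $l$th critical value $N$ times, by an isotopy
which is fixed near the critical values. This isotopy lifts to $B^4$. Its end
is a diffeomorphism $g$ of $(B^4,\Sig)$ which preserves both orientations and
acts on $\Sig$ as the $N$th power of the Dehn twist about $c_l$.

Since $g$ preserves linking numbers, it carries the twisted rim surgery on
$C$ to the twisted rim surgery on $g(C)$, for every knot $K$. For large $N$
the class
\[ [g(C)]=[C]\pm N\,(C\cdot c_l)\,[c_l] \]
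is different from $0$ and from all of the $\pm[c_i]$.
Theorem~\ref{lefschetz}, applied to the curve $g(C)$, completes the proof.
\end{proof}

\begin{thebibliography}{AGV}

\bibitem[Ak]{Ak} S. Akbulut, {\em Variations on Fintushel--Stern knot surgery
on 4-manifolds}, Turkish J. Math. {\bf 26} (2002), 81--92.

\bibitem[AGV]{AGV} V. Arnold, S. Gusein-Zade and A. Varchenko,
{\em Singularities of Differentiable Maps, Vol.~II}, Birkh\"auser, 1988.

\bibitem[BS]{BS} R. \.I. Baykur and N. Sunukjian, {\em Exotic knottings and
symmetries of surfaces in 4-manifolds}, arXiv:2607.27751.

\bibitem[CP]{CP} A. Conway and M. Powell, {\em Embedded surfaces with
infinite cyclic knot group}, Geom. Topol. {\bf 27} (2023), 739--821.

\bibitem[FS]{FS} R. Fintushel and R. Stern, {\em Surfaces in 4-manifolds},
Math. Res. Lett. {\bf 4} (1997), 907--914.

\bibitem[FJR]{FJR} S. Friedl, A. Juh\'asz and J. Rasmussen, {\em The
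decategorification of sutured Floer homology}, J. Topol. {\bf 4} (2011),
431--478.

\bibitem[Gh]{Gh} P. Ghiggini, {\em Knot Floer homology detects genus-one
fibred knots}, Amer. J. Math. {\bf 130} (2008), 1151--1169.

\bibitem[GW]{GW} J. E. Grigsby and S. Wehrli, {\em On the colored Jones
polynomial, sutured Floer homology, and knot Floer homology}, Adv. Math.
{\bf 223} (2010), 2114--2165.

\bibitem[J1]{J1} A. Juh\'asz, {\em Holomorphic discs and sutured manifolds},
Algebr. Geom. Topol. {\bf 6} (2006), 1429--1457.

\bibitem[J2]{J2} A. Juh\'asz, {\em Cobordisms of sutured manifolds and the
functoriality of link Floer homology}, Adv. Math. {\bf 299} (2016),
940--1038.

\bibitem[JMZ]{JMZ} A. Juh\'asz, M. Miller and I. Zemke, {\em Transverse
invariants and exotic surfaces in the 4-ball}, Geom. Topol. {\bf 25} (2021),
2963--3012.

\bibitem[Ki]{Kim} H. J. Kim, {\em Modifying surfaces in 4-manifolds by twist
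spinning}, Geom. Topol. {\bf 10} (2006), 27--56.

\bibitem[KR]{KR} H. J. Kim and D. Ruberman, {\em Topological triviality of
smoothly knotted surfaces in 4-manifolds}, Trans. Amer. Math. Soc. {\bf 360}
(2008), 5869--5881.

\bibitem[Kr]{Kr} P. Kronheimer, {\em Minimal genus in $S^1\x M^3$}, Invent.
Math. {\bf 135} (1999), 45--61.

\bibitem[LLP]{LLP} A. Levine, T. Lidman and L. Piccirillo, {\em New
constructions and invariants of closed exotic 4-manifolds}, arXiv:2307.08130.

\bibitem[Ma]{Mark} T. Mark, {\em Knotted surfaces in 4-manifolds}, Forum
Math. {\bf 25} (2013), 597--637.

\bibitem[Ni]{Ni} Y. Ni, {\em Knot Floer homology detects fibred knots},
Invent. Math. {\bf 170} (2007), 577--608.

\bibitem[OS1]{OSg} P. Ozsv\'ath and Z. Szab\'o, {\em Holomorphic disks and
genus bounds}, Geom. Topol. {\bf 8} (2004), 311--334.

\bibitem[OS2]{OSs} P. Ozsv\'ath and Z. Szab\'o, {\em Holomorphic triangle
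invariants and the topology of symplectic four-manifolds}, Duke Math. J.
{\bf 121} (2004), 1--34.

\bibitem[Q]{Q} F. Quinn, {\em Isotopy of 4-manifolds}, J. Differential Geom.
{\bf 24} (1986), 343--372; see also the correction by D. Gabai, D. Gay,
D. Hartman, V. Krushkal and M. Powell, {\em Pseudo-isotopies of simply
connected 4-manifolds}.

\bibitem[RZ]{RZ} Q. Ren and F.-R. Zhan, {\em Insensitivity of Khovanov
homology under rim surgery}, arXiv:2607.25302.

\bibitem[W1]{Wa2} F. Waldhausen, {\em Eine Klasse von 3-dimensionalen
Mannigfaltigkeiten I, II}, Invent. Math. {\bf 3} (1967), 308--333, and
{\bf 4} (1967), 87--117.

\bibitem[W2]{Wa} F. Waldhausen, {\em On irreducible 3-manifolds which are
sufficiently large}, Ann. of Math. {\bf 87} (1968), 56--88.

\bibitem[Z1]{Z1} I. Zemke, {\em Link cobordisms and functoriality in link
Floer homology}, J. Topol. {\bf 12} (2019), 94--220.

\bibitem[Z2]{Z2} I. Zemke, {\em Link cobordisms and absolute gradings on link
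Floer homology}, Quantum Topol. {\bf 10} (2019), 207--323.

\bibitem[Z3]{Zr} I. Zemke, {\em Knot Floer homology obstructs ribbon
concordance}, Ann. of Math. {\bf 190} (2019), 931--947.

\end{thebibliography}

\end{document}
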